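\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\DD}{\mathcal{D}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}

\title[Square functions for symmetric semigroups in UMD spaces]
{UMD Banach spaces and square functions associated with arbitrary symmetric contraction semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\gamma$-radonifying square functions of every symmetric contraction semigroup give equivalent norms on $L^p(\Omega,\B)$, modulo fixed points, for every UMD space $\B$. The generator has a bounded $H^\infty$-calculus of any angle larger than $\arcsin\frac{\beta^2-1}{\beta^2+1}$, where $\beta$ is the UMD constant. This removes the interpolation hypothesis from a theorem of Hyt\"onen and solves a problem of Xu. Conversely, the equivalence for a single square function, associated with any magnetic Schr\"odinger operator with nonnegative potential or with any Laguerre operator, implies the UMD property.
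\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,\mu)$ be a $\sigma$-finite measure space and let $A$ be a nonnegative selfadjoint operator on $L^2(\Omega)$. The family $T_t=e^{-tA}$, $t>0$, is a \emph{symmetric contraction semigroup} when
$$\|T_tf\|_{L^q(\Omega)}\le\|f\|_{L^q(\Omega)},\quad f\in L^2(\Omega)\cap L^q(\Omega),\ 1\le q\le\infty.$$
If the $T_t$ are also positive and $T_t1=1$, it is a \emph{symmetric diffusion semigroup}. Let $\Pi$ be the orthogonal projection onto $\ker A$. For diffusion semigroups, integers $k\ge1$ and $1<p<\infty$, Stein \cite{Ste} showed that
\begin{equation}\label{scalar}
\Big\|\Big(\int_0^\infty|t^k\partial_t^kT_tf|^2\frac{dt}{t}\Big)^{1/2}\Big\|_{L^p(\Omega)}\sim\|f-\Pi f\|_{L^p(\Omega)}.
\end{equation}
We are concerned with the version of \eqref{scalar} for functions with values in a Banach space $\B$. All our spaces are complex; real ones can be complexified.

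The UMD constant $\beta_p(\B)$ is the least $\beta$ such that
$$\Big\|\sum_{j=0}^N a_jd_j\Big\|_{L^p(\B)}\le\beta\Big\|\sum_{j=0}^N d_j\Big\|_{L^p(\B)}$$
for all $\B$-valued martingale difference sequences $(d_j)$, with arbitrary first term, and all complex $|a_j|\le1$. The space is UMD when this constant is finite for one, and then for every, $1<p<\infty$. In that case $\B^*$ is UMD and $\B$ has finite cotype (see \cite{HNVW1,HNVW2}).

We write $H=L^2((0,\infty),dt/t)$. The space $\gamma(H,\B)$ is the completion of the finite rank operators $T:H\to\B$ in the norm
$$\|T\|_{\gamma(H,\B)}=\Big(\E\Big\|\sum_\nu\gamma_\nu Th_\nu\Big\|_\B^2\Big)^{1/2},$$
where $(h_\nu)$ is an orthonormal basis and $(\gamma_\nu)$ are independent standard complex Gaussians. A function $F\in H\otimes\B$ is regarded as the operator $h\mapsto\int_0^\infty F(t)h(t)\,dt/t$. Put $\DD_p(\B)=(L^2(\Omega)\cap L^p(\Omega))\otimes\B$. For a real number $k>0$ we define
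$$\GG^k_{A,\B}(f)(x,t)=(tA)^ke^{-tA}f(x),\quad f\in\DD_p(\B).$$
By the spectral theorem $\GG^k_{A,\B}(f)(x,\cdot)\in H\otimes\B$ for almost every $x$. For integer $k$ this function is $(-1)^kt^k\partial_t^kT_tf(x)$.

Kaiser and Weis \cite{KaW} extended \eqref{scalar} to all UMD spaces for wavelet transforms on $\R^n$, a class that contains the classical heat square functions. Hyt\"onen \cite{Hy} did so for subordinated diffusion semigroups. For a general diffusion semigroup he needed $\B$ to embed in a complex interpolation space between a Hilbert space and a UMD space. Betancor, Castro, Fari\~na and Rodr\'{\i}guez-Mesa \cite[Theorem 1.1]{BCFR} avoided this hypothesis in three cases, by comparing heat kernels with the Euclidean one: the Hermite operator, the operators $-\Delta+V$ with $n\ge3$ and $V$ in a reverse H\"older class $RH_s(\R^n)$, $s>n/2$, and the Laguerre operators of order $\alpha>-1/2$. They also proved that in each case the equivalences for $k=1$ and $k=2$, taken together, imply UMD.

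The obstacle in the general case is an angle. Let $\Sigma_\sigma=\{z\ne0:|\arg z|<\sigma\}$. For UMD spaces, transference gives a bounded $H^\infty(\Sigma_\sigma)$-calculus on $L^p(\Omega,\B)$ when $\sigma>\pi/2$ (\cite{HP}), whereas $z^ke^{-z}$ is bounded only for $\sigma<\pi/2$. Xu \cite{Xu} obtained an angle below $\pi/2$ for analytic semigroups of regular contractions, again under an interpolation hypothesis. The closing problem of \cite{Xu} asks whether every symmetric diffusion semigroup is $R$-analytic on $L^p(\Omega,\B)$ for every UMD space, or equivalently, whether it always has a calculus of angle below $\pi/2$. Recently van Neerven \cite{vN1} answered this for the Ornstein--Uhlenbeck and Walsh semigroups, with dimension-free bounds (see also \cite{vN2}), and He \cite{He} found the optimal angle for general semigroups when $\B=\ell^q$. Here we restrict neither the semigroup nor the UMD space.

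For the converse we consider two families of operators. Let $n\ge1$, $\mathbf a\in L^2_{\rm loc}(\R^n,\R^n)$ and $0\le V\in L^1_{\rm loc}(\R^n)$. The Schr\"odinger operator $\LL=-(\nabla-i\mathbf a)^2+V$ is defined by the closure of the form
$$Q(f)=\int_{\R^n}\big(|\nabla f-i\mathbf af|^2+V|f|^2\big)dx,\quad f\in C_c^\infty(\R^n).$$
The choice $\mathbf a=0$, $V=|x|^2$ gives the Hermite operator. For $\alpha>-1$, the Laguerre operator
$$\LL_\alpha=\frac12\Big(-\frac{d^2}{dx^2}+x^2+\frac{\alpha^2-1/4}{x^2}\Big)$$
is the selfadjoint operator on $L^2(0,\infty)$ with eigenfunctions $e^{-x^2/2}x^{\alpha+1/2}L_j^\alpha(x^2)$ and eigenvalues $2j+\alpha+1$, $j\ge0$, where $L_j^\alpha$ are the Laguerre polynomials. These eigenfunctions lie in $L^p\cap L^{p'}$ exactly when
\begin{equation}\label{range}
-\alpha-\frac12<\frac1p<\alpha+\frac32 .
\end{equation}
This is no restriction on $p\in(1,\infty)$ if $\alpha\ge-1/2$.

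Our main result is the following.

\begin{Th}\label{main}
Let $\B$ be a Banach space. Fix $1<p<\infty$, $k>0$, a Schr\"odinger operator $\LL$ as above, and $\alpha>-1$ satisfying \eqref{range}. Then $(a)$--$(d)$ are equivalent.

$(a)$ $\B$ is UMD.

$(b)$ For every symmetric contraction semigroup $\{e^{-tA}\}_{t>0}$,
$$\|\GG^k_{A,\B}(f)\|_{L^p(\Omega,\gamma(H,\B))}\sim\|f-\Pi f\|_{L^p(\Omega,\B)},\quad f\in\DD_p(\B),$$
with constants that depend only on $\B$, $p$ and $k$.

$(c)$ $\|\GG^k_{\LL,\B}(f)\|_{L^p(\R^n,\gamma(H,\B))}\sim\|f\|_{L^p(\R^n,\B)}$ for $f\in\DD_p(\B)$.

$(d)$ $\|\GG^k_{\LL_\alpha,\B}(f)\|_{L^p((0,\infty),\gamma(H,\B))}\sim\|f\|_{L^p((0,\infty),\B)}$ for $f\in\DD_p(\B)$.
\end{Th}

The equivalences extend by density to the whole Bochner spaces. Thus Theorem~\ref{main} contains \cite[Theorem 1.1]{BCFR}. It also shows that the constants in $(c)$ do not depend on $n$, $\mathbf a$ or $V$, and that one value of $k$ suffices for the converse.

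Assertion $(b)$ comes from a multiplier theorem. For a bounded Borel function $m$ on $(0,\infty)$ we define $m(A)$ by the spectral theorem, with the convention $m(0)=0$. We set
$$\omega(\beta)=\arcsin\frac{\beta^2-1}{\beta^2+1}=\frac\pi2-2\arctan\frac1\beta,\quad\beta\ge1.$$

\begin{Th}\label{calculus}
Let $\B$ be a UMD space, $1<p<\infty$, $\beta=\beta_p(\B)$ and $\omega(\beta)<\sigma<\pi$. There is $C=C(\beta,\sigma)$ such that, for every symmetric contraction semigroup $\{e^{-tA}\}_{t>0}$,
$$\|m(A)f\|_{L^p(\Omega,\B)}\le C\|m\|_{H^\infty(\Sigma_\sigma)}\|f\|_{L^p(\Omega,\B)},\quad m\in H^\infty(\Sigma_\sigma),\ f\in\DD_p(\B).$$
\end{Th}

On a UMD space, a bounded calculus of angle less than $\pi/2$ implies $R$-analyticity (\cite[Theorem 5.3]{KW1}), and hence maximal regularity (\cite{We}). So the closing problem of \cite{Xu} has an affirmative answer.

We deduce Theorem~\ref{calculus} from a sharp statement about isometries. An operator $A$ on a Banach space $Y$ will be called \emph{$\beta$-admissible} if $\beta_p(Y)\le\beta$ for some $1<p<\infty$ and
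\begin{equation}\label{adm}
A=\sum_{j=0}^Nc_j(I-U_j),
\end{equation}
where $c_j>0$, the $U_j$ are linear isometries with $U_j^2=I$, and $U_0=-I$. The $U_j$ need not commute. The spectrum of $A$ lies in $\{\operatorname{Re}z\ge2c_0\}$, so $m(A)$ is defined for every $m$ holomorphic in $\CC_+=\Sigma_{\pi/2}$.

\begin{Th}\label{isom}
Let $\beta\ge1$. If $\sigma>\omega(\beta)$, there is $C=C(\beta,\sigma)$ such that every $\beta$-admissible operator satisfies
$$\|A^{iu}\|\le Ce^{\sigma|u|},\quad u\in\R.$$
If $0\le\sigma<\omega(\beta)$, there is no such constant.
\end{Th}

We do not claim that $\omega(\beta)$ is optimal in Theorem~\ref{calculus} as well. For $\B=\CC$ one has $\beta=\max\{p,p'\}-1$, and the optimal angle, due to Carbonaro and Dragi\v{c}evi\'c \cite{CD}, is $\arcsin|1-2/p|=\omega(\sqrt\beta)$. Hence the best angle depending only on $\beta$ lies between $\omega(\sqrt\beta)$ and $\omega(\beta)$.

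Our starting point is classical. By Rota's dilation, multipliers of Laplace transform type are compressions of martingale transforms (see \cite{Ste} and, for this formulation, Trevisan \cite{Tr}). This gives $\|A^{iu}\|\le\beta/|\Gamma(1-iu)|=o(e^{\pi|u|/2})$. We observe that, since $A^{iu}$ is a group, this bound already forces its exponential type to be less than $\pi/2$. To reach $\omega(\beta)$ we alternate martingale transforms with time reversal. The joint use of the forward and backward martingales of a reversible process goes back to Lyons and Zheng \cite{LZ}, and appears in Banach space theory in \cite{NPSS}. The examples showing sharpness are the representations of Pytlik and Szwarc \cite{PS}, with a suitable norm.

Theorems~\ref{isom} and \ref{calculus} are proved in Sections~\ref{sec:isom} and \ref{sec:calculus}. Theorem~\ref{main} is then proved for general semigroups (Section~\ref{sec:general}), Schr\"odinger operators (Section~\ref{sec:schr}) and Laguerre operators (Section~\ref{sec:lag}).

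The letters $C$ and $c$ stand for positive constants whose values may vary from line to line. Our Fourier transform is $\widehat b(\xi)=\int_\R b(x)e^{-ix\xi}dx$.

\section{Proof of Theorem~\ref{isom}}\label{sec:isom}

Fix $\beta\ge1$. For $m$ holomorphic in $\CC_+$ put
$$\|m\|_\MM=\sup\{\|m(A)\|:A\text{ is $\beta$-admissible}\},$$
and let $\MM$ consist of those $m$ for which this is finite. Positive scalars on $Y=\CC$ are admissible, so $\sup_{\lambda>0}|m(\lambda)|\le\|m\|_\MM$. Thus $\MM$ is a commutative unital normed algebra. Also, $\|m(t\,\cdot)\|_\MM=\|m\|_\MM$ for $t>0$.

\subsection{The upper estimate}
For $\lambda\in\CC_+$ and $s\in\R$ let
$$e_{\lambda,s}(x)=e^{-\lambda(s-x)}\chi_{(-\infty,s]}(x),\quad\text{so that}\quad\widehat{e_{\lambda,s}}(\xi)=\frac{e^{-is\xi}}{\lambda-i\xi}.$$
We define a bounded operator $R_\lambda$ on $L^2(\R)$ by
$$\widehat{R_\lambda b}(\xi)=\rho_\lambda(\xi)\widehat b(-\xi),\qquad\rho_\lambda(\xi)=\frac{\lambda+i\xi}{\lambda-i\xi}.$$
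Direct computation gives
\begin{equation}\label{model}
\begin{gathered}
R_\lambda e_{\lambda,s}=e_{\lambda,-s},\qquad
\chi_{(-\infty,r]}\,e_{\lambda,s}=e^{-(s-r)_+\lambda}e_{\lambda,\min\{r,s\}},\\
2\lambda\int_\R e_{\lambda,s}\,e_{\lambda,0}\,dx=e^{-|s|\lambda}.
\end{gathered}
\end{equation}
Given $a_1,\dots,a_n\in L^\infty(\R)$, acting on $L^2(\R)$ by multiplication, we set
$$m_{a_1,\dots,a_n}(\lambda)=2\lambda\int_\R\big(R_\lambda a_n\cdots R_\lambda a_1e_{\lambda,0}\big)(x)\,e_{\lambda,0}(x)\,dx,\quad\lambda\in\CC_+.$$

\begin{Lem}\label{words}
If $\|a_j\|_\infty\le1$ for all $j$, then $m_{a_1,\dots,a_n}\in\MM$ and $\|m_{a_1,\dots,a_n}\|_\MM\le\beta^n$.
\end{Lem}

\begin{proof}
Let $A$ be as in \eqref{adm}, with $\beta_p(Y)\le\beta$. Take independent Poisson point processes on $\R$ of intensities $c_0,\dots,c_N$, and attach $U_j$ to each point of the $j$-th process. For $r,s\in\R$, let $g(r,s)$ be the product, written from left to right, of the operators met when travelling from $r$ to $s$. It is a random isometry. Since $U_j^2=I$, for any $r,s,t$ we have $g(r,s)g(s,t)=g(r,t)$ almost surely. Conditioning on the number of points between $r$ and $s$ gives
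$$\E\,g(r,s)=e^{-|s-r|A}.$$

For a finitely supported function $F=\sum_sy_s\delta_s$ from $\R$ into $Y$ define the seminorm
$$[F]=\Big(\E\Big\|\sum_sg(r,s)y_s\Big\|_Y^p\Big)^{1/p}.$$
It does not depend on $r$, because changing $r$ multiplies the sum by an isometry. Consider the linear maps
\begin{equation}\label{rules}
R(y\delta_s)=y\delta_{-s},\qquad P_r(y\delta_s)=(e^{-(s-r)_+A}y)\delta_{\min\{r,s\}},\qquad J(y\delta_s)=e^{-|s|A}y.
\end{equation}
Taking $r=0$ in the definition of $[F]$, we get $\|JF\|_Y\le[F]$ by Jensen's inequality, and $[RF]=[F]$ because the law of the point processes is invariant under reflection.

Let $a=\sum_{l=1}^L\alpha_l\chi_{(r_{l-1},r_l]}$, with $r_0<\dots<r_L$ and $|\alpha_l|\le1$, and put $M_a=\sum_l\alpha_l(P_{r_l}-P_{r_{l-1}})$. We claim that
\begin{equation}\label{transform}
[M_aF]\le\beta[F].
\end{equation}
After adding intervals with $\alpha_l=0$ we may assume that $F$ is supported in $[r_0,r_L]$. Let $\mathcal F_l$ be generated by the processes in $(r_0,r_l]$. For $s>r_l$ the operator $g(r_l,s)$ is independent of $\mathcal F_l$. Therefore
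$$\E\Big(\sum_sg(r_0,s)F(s)\,\Big|\,\mathcal F_l\Big)=\sum_sg(r_0,s)(P_{r_l}F)(s),\quad 0\le l\le L.$$
Since $P_{r_L}F=F$, \eqref{transform} is the UMD inequality for this martingale.

Suppose that $a_1,\dots,a_n$ are step functions of this kind. Comparing \eqref{model} with \eqref{rules}, we find finitely many functions $q_s$, each a linear combination of exponentials $e^{-t\lambda}$, such that
$$R_\lambda a_n\cdots R_\lambda a_1e_{\lambda,0}=\sum_sq_s(\lambda)e_{\lambda,s},\qquad
RM_{a_n}\cdots RM_{a_1}(y\delta_0)=\sum_s(q_s(A)y)\delta_s.$$
Hence $m_{a_1,\dots,a_n}(\lambda)=\sum_se^{-|s|\lambda}q_s(\lambda)$, and
$$\|m_{a_1,\dots,a_n}(A)y\|_Y=\|JRM_{a_n}\cdots RM_{a_1}(y\delta_0)\|_Y\le\beta^n\|y\|_Y.$$

In general, each $a_j$ is an almost everywhere limit of such step functions, and the multiplication operators converge strongly in $L^2(\R)$. The corresponding functions $m$ converge pointwise and are locally uniformly bounded in $\CC_+$. By Vitali's theorem they converge locally uniformly, so the operators $m(A)$ converge in norm.
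\end{proof}

For $a\in L^\infty(0,\infty)$ we denote the multiplier of Laplace transform type by
$$\Lambda_a(\lambda)=\lambda\int_0^\infty a(t)e^{-\lambda t}dt.$$
By Plancherel's theorem $\int(R_\lambda b)e_{\lambda,0}=\int b\,e_{\lambda,0}$. So $\Lambda_a=m_{a_1}$ with $a_1(x)=a(-2x)\chi_{(-\infty,0)}(x)$, and
\begin{equation}\label{laplace}
\|\Lambda_a\|_\MM\le\beta\|a\|_\infty.
\end{equation}
Choosing $a(t)=t^{-iu}$ we obtain
\begin{equation}\label{gamma}
1\le\|\lambda^{iu}\|_\MM\le\frac{\beta}{|\Gamma(1-iu)|}=\beta\Big(\frac{\sinh\pi u}{\pi u}\Big)^{1/2},\quad u\ne0.
\end{equation}
The function $u\mapsto\log\|\lambda^{-iu}\|_\MM$ is subadditive and locally bounded. Hence
$$\omega:=\lim_{u\to+\infty}\frac{\log\|\lambda^{-iu}\|_\MM}{u}=\inf_{u>0}\frac{\log\|\lambda^{-iu}\|_\MM}{u}.$$
For $u=\beta^2$ the right side of \eqref{gamma} is at most $(2\pi)^{-1/2}e^{\pi u/2}$. We conclude that $0\le\omega<\pi/2$. In particular $e^{i\omega}\in\CC_+$.

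\begin{Lem}\label{evaluation}
Let $a$ be continuous on $\R$ with $|a|\le1$. Then $|m_{a,\dots,a}(e^{i\omega})|\le\beta^n$, where $a$ is repeated $n$ times.
\end{Lem}

\begin{proof}
Let $\delta>0$ and $\mathcal P_\delta=\operatorname{span}\{\lambda^{ij\delta}:j\in\mathbb Z\}$. In the completion of $\MM$ the invertible element $\lambda^{-i\delta}$ has spectral radius $e^{\delta\omega}$. So some character takes on it a value of modulus $e^{\delta\omega}$, which can be written as $(te^{i\omega})^{-i\delta}$ with $t>0$. On $\mathcal P_\delta$ this character is evaluation at $te^{i\omega}$. Since characters are contractive and the norm is dilation invariant,
\begin{equation}\label{character}
|m(e^{i\omega})|\le\|m\|_\MM,\quad m\in\mathcal P_\delta.
\end{equation}

Let $D_tb(x)=b(tx)$, $t>0$. Then $e_{t\lambda,0}=D_te_{\lambda,0}$ and $R_{t\lambda}=D_tR_\lambda D_t^{-1}$, whence
$$m_{a_1,\dots,a_n}(t\lambda)=m_{a_1(\cdot/t),\dots,a_n(\cdot/t)}(\lambda).$$
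Consequently, if each $a_l$ has the form $\chi_{\{\pm x>0\}}|x|^{iu_l}$, then $m_{a_1,\dots,a_n}$ is a constant multiple of $\lambda^{-i(u_1+\dots+u_n)}$.

For an integer $K\ge2$, extend the two functions $y\mapsto a(\pm e^y)$ periodically from $[-K,K)$. Take Fej\'er means that approximate them within $1/K$ on $[1-K,K-1]$. This produces functions $a^K$ such that $|a^K|\le1$, $a^K\to a$ pointwise off the origin, and $a^K$ is a linear combination of the functions $\chi_{\{\pm x>0\}}|x|^{ij\pi/K}$, $j\in\mathbb Z$. By multilinearity $m_{a^K,\dots,a^K}\in\mathcal P_{\pi/K}$. Now \eqref{character} and Lemma~\ref{words} give $|m_{a^K,\dots,a^K}(e^{i\omega})|\le\beta^n$, and we let $K\to\infty$.
\end{proof}

We show that $\omega\le\omega(\beta)$. We may assume $\omega>0$. Put $\lambda=e^{i\omega}$, $\rho=\rho_\lambda$ and $a(x)=e^{-2ix}$. Then $\widehat{R_\lambda ab}(\xi)=\rho(\xi)\widehat b(2-\xi)$, so $(R_\lambda a)^2$ is the Fourier multiplier with symbol $\rho(\xi)\rho(2-\xi)$. Lemma~\ref{evaluation}, with $2n$ factors, and Plancherel's theorem yield
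\begin{equation}\label{saddle}
\frac{|\rho(1)|^{2n}}{\pi}\Big|\int_\R\frac{q(\eta)^n\,d\eta}{\lambda^2+(1+\eta)^2}\Big|\le\beta^{2n},\qquad q(\eta)=\frac{\rho(1+\eta)\rho(1-\eta)}{\rho(1)^2}.
\end{equation}
The function
$$|\rho(\xi)|^2=\frac{1+\xi^2+2\xi\sin\omega}{1+\xi^2-2\xi\sin\omega}$$
attains its maximum only at $\xi=1$, this maximum is nondegenerate, and the limit at infinity is $1<|\rho(1)|^2$. Hence $\sup_{|\eta|\ge\varepsilon}|q(\eta)|<1$ for each $\varepsilon>0$. Since $q$ is even, $q(\eta)=\exp(-d\eta^2+O(\eta^4))$ near $0$, with $\operatorname{Re}d>0$. The part $|\eta|\ge\varepsilon$ of the integral decays exponentially in $n$. On the rest we replace $\eta$ by $\eta/\sqrt n$ and use dominated convergence. We obtain
$$\lim_{n\to\infty}\sqrt n\int_\R\frac{q(\eta)^n\,d\eta}{\lambda^2+(1+\eta)^2}=\frac{\sqrt{\pi/d}}{\lambda^2+1}\ne0.$$
Taking $n$-th roots in \eqref{saddle} leads to
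$$\frac{1+\sin\omega}{1-\sin\omega}=|\rho(1)|^2\le\beta^2,$$
that is, $\omega\le\omega(\beta)$. The growth of $\|\lambda^{iu}\|_\MM$ as $u\to+\infty$ is estimated in the same way, with $e^{-i\omega}$ and $e^{2ix}$ in place of $e^{i\omega}$ and $e^{-2ix}$. Together with the local bound \eqref{gamma}, this proves
\begin{equation}\label{bip}
\|\lambda^{iu}\|_\MM\le C(\beta,\sigma)e^{\sigma|u|},\quad u\in\R,\ \sigma>\omega(\beta).
\end{equation}

\subsection{Sharpness}
Let $0\le\sigma<\theta<\omega(\beta)$. Put $\tau=\tan\theta$ and $\kappa=(1+\sin\theta)/\cos\theta$. Then $1<\kappa<\beta$ and $\kappa^2=1+2\tau\kappa$. For $\varepsilon>0$, the number $z=(1-\varepsilon e^{i\theta})/(1+\varepsilon e^{i\theta})$ satisfies $|z|<1$ and $2|\operatorname{Im}z|=\tau(1-|z|^2)$. We fix $\varepsilon$ so small, and then $r<1$ so close to $1$, that $\arg(1-rz)>\sigma$. Define $w>0$ by $1/w=(1-|z|^2)(1-\tau/\kappa)$.

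Let $G$ be the free product of $N$ groups of order two, with generators $s_1,\dots,s_N$ and identity $e$. The edges $\{x,xs_j\}$ make $G$ a tree. Given a root $o\in G$, let $x^-$ be the neighbour of $x\ne o$ in the direction of $o$. Every finitely supported $v:G\to\CC$ has a unique expansion
$$v=v_o\delta_o+\sum_{x\ne o}v_x(\delta_x-z\delta_{x^-}),\quad\text{and we set}\quad\|v\|_o^2=w|v_o|^2+\sum_{x\ne o}|v_x|^2.$$
We regard $v_x$ as the coefficient of the edge $\{x^-,x\}$.

When the root moves to a neighbour $o'$, only the coefficients of the root and of the edge $\{o,o'\}$ change. Call them $\xi,\eta$ before the move and $\xi',\eta'$ after it. From
$$\xi\delta_o+\eta(\delta_{o'}-z\delta_o)=\xi'\delta_{o'}+\eta'(\delta_o-z\delta_{o'})$$
we get $\xi=\eta'+z\eta$ and $\xi'=\eta+z\eta'$. Using $2|\eta||\eta'|\le\kappa|\eta|^2+|\eta'|^2/\kappa$, it follows that
$$|\xi'|^2-|\xi|^2\le(1-|z|^2)\big(|\eta|^2-|\eta'|^2+2\tau|\eta||\eta'|\big)\le\frac{\kappa^2|\eta|^2-|\eta'|^2}{w}.$$
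Along the geodesic between two roots $o$ and $o''$ each edge is crossed once. Adding these inequalities gives $\|v\|_{o''}\le\kappa\|v\|_o$.

Let $Y$ be the completion for the norm $\|v\|=\sup_o\|v\|_o$. Since $\|v\|_e\le\|v\|\le\kappa\|v\|_e$ and $\|\cdot\|_e$ is a Hilbert norm, $\beta_2(Y)\le\kappa<\beta$. The left translations $U_j$ by $s_j$ are isometric involutions of $Y$. So $A_N=I-rS$, where $S=N^{-1}\sum_{j=1}^NU_j$, is $\beta$-admissible. We have $S\delta_e-z\delta_e=N^{-1}\sum_j(\delta_{s_j}-z\delta_e)$ and $\|\delta_e\|\ge\sqrt w$. Hence the unit vector $v=\delta_e/\|\delta_e\|$ satisfies
$$\|S^lv-z^lv\|\le l\kappa(wN)^{-1/2},\quad l\ge1.$$
The Taylor series of $\zeta\mapsto(1-r\zeta)^{-iu}$ has radius of convergence greater than $1$. Letting $N\to\infty$ we get
$$\|\lambda^{-iu}\|_\MM\ge|(1-rz)^{-iu}|=e^{u\arg(1-rz)},\quad u>0.$$
Since $\arg(1-rz)>\sigma$, the proof of Theorem~\ref{isom} is complete.

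\section{Proof of Theorem~\ref{calculus}}\label{sec:calculus}

Fix $\B\ne\{0\}$ and $p$. For a nonnegative selfadjoint operator $A$ on $L^2(\Omega)$, let $\|m\|_A\in[0,\infty]$ be the norm of $m(A)$ on $\DD_p(\B)$, with respect to the norm of $L^p(\Omega,\B)$. This quantity is submultiplicative. We will often use that bounds in $L^p(\Omega,\B)$ pass to limits in $L^2(\Omega,\B)$, by Fatou's lemma.

\begin{Lem}\label{transfer}
Suppose that $\beta_p(\B)\le\beta$ and that $\{e^{-tA}\}_{t>0}$ is a symmetric contraction semigroup. Then $\|m\|_A\le2\|m\|_\MM$ for every $m\in\MM$.
\end{Lem}

\begin{proof}
Consider first a Hermitian $N\times N$ matrix $S=(s_{xy})$ with $\sum_y|s_{xy}|\le1$ for every $x$. Let $Y=\ell^p_N(\B)$, so that $\beta_p(Y)\le\beta$. For $x<y$ and $s_{xy}\ne0$, let $U_{xy}$ act on $Y$ by
$$(U_{xy}f)(x)=\frac{s_{xy}}{|s_{xy}|}f(y),\qquad(U_{xy}f)(y)=\frac{s_{yx}}{|s_{xy}|}f(x),$$
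leaving the other coordinates fixed. Let $U_x$ change the sign of the coordinate $x$. These are isometric involutions, and
$$I-S=\sum_{x<y}|s_{xy}|(I-U_{xy})+\frac12\sum_x\Big(1-s_{xx}-\sum_{y\ne x}|s_{xy}|\Big)(I-U_x).$$
The coefficients are nonnegative. So $\varepsilon I+\varepsilon^{-1}(I-S)$ is $\beta$-admissible for every $\varepsilon>0$.

Now let $f\in\DD_p(\B)$. Each $T_t$ is dominated by a positive contraction of $L^1$ and $L^\infty$, and is therefore contractive on $L^p(\Omega,\B)$. The same holds for $\Pi=\lim_{t\to\infty}T_t$. As $m(A)f=m(A)(f-\Pi f)$, it suffices to prove
\begin{equation}\label{goal}
\|m(A)f\|_{L^p(\Omega,\B)}\le\|m\|_\MM\|f\|_{L^p(\Omega,\B)}\quad\text{when }\Pi f=0.
\end{equation}

Replacing $\Omega$ by $\Omega\times(0,1)$ and $T_t$ by $T_t\otimes I$, we may assume that $\mu$ has no atoms. Consider the orthogonal projections $\mathcal E$ onto the span of the indicators of finitely many disjoint sets of equal finite measure. They are contractive on every $L^q(\Omega,\B)$. A net of them converges strongly to $I$ in $L^2(\Omega)$: approximate finitely many given functions by simple ones, cut their common level sets into pieces of the same small measure, and discard the remainders.

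On the range of $\mathcal E$, the operator $\mathcal ET_\varepsilon\mathcal E$ is a matrix $S$ as above. Thus $A_{\varepsilon,\mathcal E}=\varepsilon I+\varepsilon^{-1}(I-\mathcal ET_\varepsilon\mathcal E)$ satisfies
$$\|m(A_{\varepsilon,\mathcal E})\mathcal Ef\|_{L^p(\Omega,\B)}\le\|m\|_\MM\|f\|_{L^p(\Omega,\B)}.$$
The selfadjoint operators $A_{\varepsilon,\mathcal E}$ have spectrum in $[\varepsilon,\varepsilon+1/\varepsilon]$ and converge strongly to $A_\varepsilon=\varepsilon I+\varepsilon^{-1}(I-T_\varepsilon)$. By polynomial approximation, $m(A_{\varepsilon,\mathcal E})\mathcal Ef\to m(A_\varepsilon)f$ in $L^2$. Finally, $m$ is bounded and continuous on $(0,\infty)$ and $\Pi f=0$. So the spectral theorem gives $m(A_\varepsilon)f\to m(A)f$ in $L^2$ as $\varepsilon\to0$, and \eqref{goal} follows.
\end{proof}

The next lemma is a variant of a theorem of Cowling, Doust, McIntosh and Yagi \cite[Theorem 5.4]{CDMY}. We include a proof to keep track of the constants.

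\begin{Lem}\label{synthesis}
Let $A$ be nonnegative and selfadjoint, and let $0\le\theta<\sigma<\pi$. Assume that $\|\Lambda_a\|_A\le M\|a\|_\infty$ for $a\in L^\infty(0,\infty)$ and that $\|\lambda^{ij}\|_A\le Me^{\theta|j|}$ for $j\in\mathbb Z$. Then
$$\|m\|_A\le C(\theta,\sigma)M^2\|m\|_{H^\infty(\Sigma_\sigma)},\quad m\in H^\infty(\Sigma_\sigma).$$
\end{Lem}

\begin{proof}
The function $w(x)=\exp(x-e^x)$ has Fourier transform $\Gamma(1-i\xi)$, which never vanishes. Choose $\zeta\in C_c^\infty(-1,1)$ with $\sum_j\zeta(\cdot-j)=1$, and define $\phi$ by $\widehat\phi=\zeta/\widehat w$. Then $\phi$ is entire and decays rapidly in horizontal strips. Put
$$b_j(x)=\int_\R e^{-ijy}m(e^y)\phi(x-y)\,dy.$$
With $\tau=(\theta+\sigma)/2$, moving the line of integration to $\operatorname{Im}y=-\tau\operatorname{sgn}j$ gives $\|b_j\|_\infty\le Ce^{-\tau|j|}\|m\|_{H^\infty(\Sigma_\sigma)}$. The series $\sum_je^{ijx}(b_j*w)(x)$ therefore converges uniformly. Its $j$-th term is obtained from $m(e^x)$ by the Fourier multiplier $\zeta(\cdot-j)$, so its sum is $m(e^x)$. Setting $a_j(t)=b_j(-\log t)$, we have $(b_j*w)(\log\lambda)=\Lambda_{a_j}(\lambda)$. Hence
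$$m(\lambda)=\sum_{j\in\mathbb Z}\lambda^{ij}\Lambda_{a_j}(\lambda)$$
uniformly on $(0,\infty)$, and $\|m\|_A\le CM^2\sum_je^{(\theta-\tau)|j|}\|m\|_{H^\infty(\Sigma_\sigma)}$.
\end{proof}

By Lemma~\ref{transfer}, \eqref{laplace} and \eqref{bip}, the hypotheses of Lemma~\ref{synthesis} hold for any $\theta\in(\omega(\beta),\sigma)$, with $M=M(\beta,\theta)$. This proves Theorem~\ref{calculus}.

\section{Proof of Theorem~\ref{main} for symmetric contraction semigroups}\label{sec:general}

We establish here $(a)\Rightarrow(b)$. The passage from a functional calculus to square functions is known (Kalton and Weis \cite{KW2}); the frame argument below follows Haak and Haase \cite{HH}. We write $\psi(z)=z^ke^{-z}$, and $\overline Af=\overline{A\overline f}$ for the transpose of $A$. By the spectral theorem, for $h\in H$,
\begin{equation}\label{coeff}
\int_0^\infty\GG^k_{A,\B}(f)(\cdot,t)h(t)\frac{dt}t=\varphi_h(A)f,\qquad\varphi_h(z)=\int_0^\infty\psi(tz)h(t)\frac{dt}t.
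\end{equation}

\begin{Prop}\label{square}
Let $\B$ be UMD, $0<\sigma<\pi/2$, and let $A$ be nonnegative and selfadjoint. Assume that, for all $m\in H^\infty(\Sigma_\sigma)$, the operators $m(A)$ on $L^p(\Omega,\B)$ and $m(\overline A)$ on $L^{p'}(\Omega,\B^*)$ have norm at most $M\|m\|_{H^\infty(\Sigma_\sigma)}$. Then
$$\|\GG^k_{A,\B}(f)\|_{L^p(\Omega,\gamma(H,\B))}\sim\|f-\Pi f\|_{L^p(\Omega,\B)},\quad f\in\DD_p(\B),$$
with constants depending only on $\B$, $p$, $k$, $\sigma$ and $M$.
\end{Prop}

\begin{proof}
Take a real $\eta\in C_c^\infty(-1,1)$ with $\sum_j\eta(\cdot-j)^2=1$. For $\nu=(j,l)\in\mathbb Z^2$ define $h_\nu(e^x)=2^{-1/2}\eta(x-j)e^{i\pi lx}$. By Parseval's identity, $\sum_\nu|\langle h,h_\nu\rangle|^2=\|h\|_H^2$ for $h\in H$. For a finite rank operator $T$, the Gaussian vector $\sum_\nu\gamma_\nu Th_\nu$ thus has the same covariance as the one built from an orthonormal basis. So it can be used to compute $\|T\|_{\gamma(H,\B)}$.

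For $z\in\Sigma_\sigma$ and $r=0,1,2$ we have $|\partial_x^r\psi(e^xz)|\le C(e^x|z|)^k\exp(-ce^x|z|)$. Two integrations by parts give
$$\sum_\nu|\varphi_{h_\nu}(z)|\le\sum_l\frac{C}{1+l^2}\int_\R(e^x|z|)^k\exp(-ce^x|z|)\,dx\le C,\quad z\in\Sigma_\sigma.$$
In a space of finite cotype, all the moments of a Gaussian sum and of the corresponding sum with random signs $\varepsilon_\nu$ are comparable (\cite[Chapters 6 and 7]{HNVW2}). By \eqref{coeff} and Fatou's lemma,
$$\|\GG^k_{A,\B}(f)\|^p_{L^p(\Omega,\gamma(H,\B))}\le C\sup_{Z\text{ finite}}\E\Big\|\sum_{\nu\in Z}\varepsilon_\nu\varphi_{h_\nu}(A)f\Big\|^p_{L^p(\Omega,\B)}\le C\|f\|^p_{L^p(\Omega,\B)}.$$
The hypothesis with $m=1$ shows that $f-\Pi f\in\DD_p(\B)$. Substituting this function for $f$ gives the upper estimate.

The same bound holds for $\overline A$, $\B^*$ and $p'$. For $g\in\DD_{p'}(\B^*)$ the spectral theorem gives
$$\int_\Omega\langle g,f-\Pi f\rangle\,d\mu=\frac{4^k}{\Gamma(2k)}\int_\Omega\int_0^\infty\big\langle\GG^k_{\overline A,\B^*}(g),\GG^k_{A,\B}(f)\big\rangle\frac{dt}t\,d\mu.$$
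Expanding in a real orthonormal basis of $H$ and using $\E\,\overline{\gamma_\nu}\gamma_{\nu'}=\delta_{\nu\nu'}$, we see that the inner integral is bounded by the product of the two $\gamma$-norms. H\"older's inequality and the supremum over $g$ in the unit ball of $L^{p'}(\Omega,\B^*)$ give the lower estimate.
\end{proof}

If $\{e^{-tA}\}_{t>0}$ is a symmetric contraction semigroup, so is $\{e^{-t\overline A}\}_{t>0}$. Theorem~\ref{calculus}, applied to $\B$ and to $\B^*$, provides $\sigma<\pi/2$ and $M$ depending only on $\B$ and $p$. This proves $(a)\Rightarrow(b)$.

Note that $t\mapsto\psi(tA)$ is norm continuous on $L^p(\Omega,\B)$. Hence the continuous extension of $\GG^k_{A,\B}$ to $L^p(\Omega,\B)$, evaluated at $h\in C_c(0,\infty)$, is still given by $\int_0^\infty h(t)\psi(tA)f\,dt/t$.

\section{Proof of Theorem~\ref{main} for Schr\"odinger operators}\label{sec:schr}

\subsection{} \fbox{$(b)\Rightarrow(c)$} The diamagnetic inequality (Simon \cite{Si}) states that $|e^{-t\LL}f|\le e^{t\Delta}|f|$ under our assumptions on $\mathbf a$ and $V$. So $\{e^{-t\LL}\}_{t>0}$ is a symmetric contraction semigroup. Letting $t\to\infty$ shows that $\Pi=0$, and $(c)$ is a particular case of $(b)$.

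\subsection{} \fbox{$(c)\Rightarrow(a)$} As in \cite{BCFR}, we go through imaginary powers. The following proposition replaces the comparison between the orders $1$ and $2$ used there.

\begin{Prop}\label{single}
Let $\B$ be a Banach space, $k>0$ and $u\in\R$. There is $C=C(k,u)$ such that, for every nonnegative selfadjoint $A$ and every $f\in L^2(\Omega)\otimes\B$,
$$\|\GG^k_{A,\B}(A^{iu}f)(x,\cdot)\|_{\gamma(H,\B)}\le C\|\GG^k_{A,\B}(f)(x,\cdot)\|_{\gamma(H,\B)},\quad\text{a.e. }x\in\Omega.$$
\end{Prop}

\begin{proof}
Let $\widetilde h(v)=\int_0^\infty h(t)t^{-iv}dt/t$ be the Mellin transform on $H$, and define $K$ by
$$\widetilde{Kh}(v)=\frac{\Gamma(k-iv)}{\Gamma(k-i(v+u))}\,\widetilde h(v+u),\quad v\in\R.$$
By Stirling's formula the quotient is bounded in $v$, so $K$ is bounded on $H$. For $\lambda>0$ the Mellin transform of $\psi(\lambda\,\cdot)$ is $\Gamma(k-iv)\lambda^{iv}$. Hence $K\psi(\lambda\,\cdot)=\lambda^{iu}\psi(\lambda\,\cdot)$. If $K'$ is the transpose of $K$, this means that $\varphi_{K'h}(\lambda)=\lambda^{iu}\varphi_h(\lambda)$. Applying \eqref{coeff} to a countable dense set of functions $h$, we get
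$$\GG^k_{A,\B}(A^{iu}f)(x,\cdot)=\GG^k_{A,\B}(f)(x,\cdot)\circ K',\quad\text{a.e. }x\in\Omega.$$
It remains to use the ideal property $\|TK'\|_{\gamma(H,\B)}\le\|K'\|\,\|T\|_{\gamma(H,\B)}$ (\cite[Chapter 9]{HNVW2}).
\end{proof}

Guerre-Delabri\`ere \cite{GD} proved that $\B$ is UMD if, for some $1<p<\infty$, all the operators $(-d^2/dx^2)^{iu}$, $u\in\R$, are bounded on $L^p(\R,\B)$. We use this theorem through the next lemma.

\begin{Lem}\label{blowup}
Let $A_r$, $0<r<1$, be nonnegative selfadjoint operators on $L^2(\R^n)$ such that $(A_r-i)^{-1}\to(-\Delta-i)^{-1}$ weakly as $r\to0$. If $\sup_r\|\lambda^{iu}\|_{A_r}<\infty$ for every $u\in\R$, then $\B$ is UMD.
\end{Lem}

\begin{proof}
The adjoints also converge weakly. Since $\|(A_r\mp i)^{-1}g\|_2^2=|\operatorname{Im}\langle(A_r\mp i)^{-1}g,g\rangle|$, the resolvents converge strongly. Therefore $\zeta(A_r)\to\zeta(-\Delta)$ strongly for $\zeta\in C_c(0,\infty)$ (\cite[Theorems VIII.19 and VIII.20]{RS}). Applying this to $\zeta$ and to $\lambda^{iu}\zeta$, we see that $A_r^{iu}g\to(-\Delta)^{iu}g$ for $g$ in the range of $\zeta(-\Delta)$. The union of these ranges is dense in $L^2(\R^n)$, so the convergence holds for all $g$.

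It follows that the Fourier multiplier $|\xi|^{2iu}$ is bounded on $L^p(\R^n,\B)$. By a linear change of variables, the multipliers $(\xi_1^2+\varepsilon(\xi_2^2+\dots+\xi_n^2))^{iu}$, $\varepsilon>0$, have the same norm. Letting $\varepsilon\to0$ and testing on product functions, we find that $(-d^2/dx^2)^{iu}$ is bounded on $L^p(\R,\B)$.
\end{proof}

Assume $(c)$. By the scalar case of Theorem~\ref{calculus}, $\LL^{iu}$ maps $\DD_p(\B)$ into itself. Then $(c)$ and Proposition~\ref{single} give $\|\lambda^{iu}\|_\LL<\infty$ for every $u\in\R$.

Let $x_0$ be a Lebesgue point of $|\mathbf a|^2+V$. Let $A_r$ be the Schr\"odinger operator with potentials
$$\mathbf a_r(x)=r\mathbf a(x_0+rx),\qquad V_r(x)=r^2V(x_0+rx),$$
and let $Q_r$ be its form. The map $f\mapsto f(x_0+r\,\cdot)$ conjugates $r^2\LL$ to $A_r$, so $\|\lambda^{iu}\|_{A_r}=\|\lambda^{iu}\|_\LL$. Moreover, the integral of $|\mathbf a_r|^2+V_r$ over any fixed ball is $O(r^2)$.

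For $g\in L^2(\R^n)$, the function $v_r=(A_r-i)^{-1}g$ satisfies $\|v_r\|_2\le\|g\|_2$ and $Q_r(v_r)\le\|g\|_2^2$. If $\phi\in C_c^\infty(\R^n)$, the Cauchy--Schwarz inequality gives
$$|Q_r(v_r,\phi)+\langle v_r,\Delta\phi\rangle|\le\|g\|_2\big(\|\mathbf a_r\cdot\nabla\phi\|_2+\|\mathbf a_r\phi\|_2+\|V_r^{1/2}\phi\|_2\big)\longrightarrow0.$$
Since $Q_r(v_r,\phi)-i\langle v_r,\phi\rangle=\langle g,\phi\rangle$, every weak limit point $v\in L^2(\R^n)$ of $v_r$ solves $(-\Delta-i)v=g$ in the sense of distributions. Thus $v_r\to(-\Delta-i)^{-1}g$ weakly, and Lemma~\ref{blowup} shows that $\B$ is UMD.

\section{Proof of Theorem~\ref{main} for Laguerre operators}\label{sec:lag}

The Laguerre semigroup is contractive on all the spaces $L^q(0,\infty)$ only when $\alpha=-1/2$ or $\alpha\ge1/2$ (Nowak and Stempak \cite{NS}). So $(d)$ is not a particular case of $(b)$. We apply Theorem~\ref{calculus} in a weighted space and then change the weight.

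\subsection{} \fbox{$(a)\Rightarrow(d)$} By the Hille--Hardy formula (\cite[(1.1.47)]{Th}), the kernel of $e^{-t\LL_\alpha}$ is
$$W_t(x,y)=\frac{(xy)^{\alpha+1/2}}{(\sinh t)^{\alpha+1}}\exp\Big(-\frac{x^2+y^2}2\coth t\Big)F\Big(\frac{xy}{\sinh t}\Big),$$
where
$$F(z)=z^{-\alpha}I_\alpha(z)=\sum_{j=0}^\infty\frac{z^{2j}}{2^{2j+\alpha}j!\,\Gamma(j+\alpha+1)}.$$
Let $h(x)=x^{\alpha+1/2}$. Integration term by term gives
$$\int_0^\infty W_t(x,y)h(y)\,dy=(\cosh t)^{-\alpha-1}e^{-x^2(\tanh t)/2}h(x)\le h(x).$$
The kernel is positive and symmetric, so $f\mapsto h^{-1}e^{-t\LL_\alpha}(hf)$ is a symmetric contraction semigroup for the measure $h^2dx$.

For $\delta\in\R$, let $N_\delta(m)$ be the norm of $m(\LL_\alpha)$ in $L^p((0,\infty),x^\delta dx,\B)$, computed on bounded functions with compact support in $(0,\infty)$ and finite dimensional range. Put $\delta_0=(2-p)(\alpha+1/2)$. Theorem~\ref{calculus} gives $\sigma_0<\pi/2$ such that
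\begin{equation}\label{weight0}
N_{\delta_0}(\Lambda_a)\le C\|a\|_\infty,\qquad N_{\delta_0}(\lambda^{iu})\le Ce^{\sigma_0|u|}.
\end{equation}

\begin{Lem}\label{weights}
If $-\alpha-1/2<(1+\delta)/p<\alpha+3/2$, then $N_\delta(\Lambda_a)\le C\|a\|_\infty$ for every $a\in L^\infty(0,\infty)$.
\end{Lem}

\begin{proof}
Let $\|a\|_\infty\le1$. As in \cite{BCFR}, we separate a local and a global part. Put $f_j=f\chi_{[2^j,2^{j+1})}$ and $J_j=[2^{j-1},2^{j+2})$. The intervals $J_j$ have bounded overlap, so \eqref{weight0} gives
\begin{align*}
\int_0^\infty\Big\|\sum_j\chi_{J_j}\Lambda_a(\LL_\alpha)f_j\Big\|_\B^px^\delta dx
&\le C\sum_j2^{j(\delta-\delta_0)}\int_0^\infty\|f_j\|_\B^px^{\delta_0}dx\\
&\le C\int_0^\infty\|f\|_\B^px^\delta dx.
\end{align*}

The remainder involves only pairs with $y\le x/2$ or $y\ge2x$. For them $xy\le2\varrho/5$, where $\varrho=x^2+y^2$. Since $F$ is entire of exponential type $1$, we have $F(z)+zF'(z)\le Ce^{9z/8}$ for $z>0$. Write $s=\sinh t$ and note that $1/s\le\coth t$. Differentiating the kernel we obtain
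$$|\partial_tW_t(x,y)|\le C\frac{(xy)^{\alpha+1/2}}{s^{\alpha+1}}\Big(1+\frac\varrho s\Big)e^{-\varrho/(20s)}\coth t.$$
As $\coth t\,dt=ds/s$ and $\alpha>-1$,
$$\int_0^\infty|\partial_tW_t(x,y)|\,dt\le C\mathcal K(x,y),\qquad\mathcal K(x,y)=\frac{(xy)^{\alpha+1/2}}{(x^2+y^2)^{\alpha+1}}.$$
Now $\Lambda_a(\LL_\alpha)$ is the strong limit in $L^2$ of $-\int_{1/N}^Na(t)\partial_te^{-t\LL_\alpha}dt$. Hence the remainder is bounded almost everywhere by
$$C\int_0^\infty\mathcal K(x,y)\|f(y)\|_\B\,dy=C\int_0^\infty\mathcal K(1,y)\|f(xy)\|_\B\,dy.$$
By Minkowski's inequality, this operator has norm at most $C\int_0^\infty\mathcal K(1,y)y^{-(1+\delta)/p}dy$ on $L^p(x^\delta dx)$. The last integral is finite by the assumption on $\delta$.
\end{proof}

Taking $a(t)=t^{-iu}$ we get $N_\delta(\lambda^{iu})\le Ce^{\pi|u|/2}$ for every $\delta$ as in Lemma~\ref{weights}. By \eqref{range}, these $\delta$ form an open interval containing $0$. So $0=\vartheta\delta_0+(1-\vartheta)\delta_1$ for some $\vartheta\in(0,1)$ and some $\delta_1$ in that interval. We interpolate with \eqref{weight0}, by applying the three lines theorem to the family $x^{\zeta/p}\LL_\alpha^{iu}x^{-\zeta/p}$. This yields
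$$N_0(\lambda^{iu})\le Ce^{\theta|u|},\qquad\theta=\vartheta\sigma_0+(1-\vartheta)\frac\pi2<\frac\pi2.$$
By truncation, $N_0(m)=\|m\|_{\LL_\alpha}$. Lemma~\ref{synthesis} now gives a bounded $H^\infty(\Sigma_\sigma)$-calculus for $\LL_\alpha$ on $L^p((0,\infty),\B)$, for some $\sigma<\pi/2$. Condition \eqref{range} is unchanged when $p$ is replaced by $p'$, and $\overline{\LL_\alpha}=\LL_\alpha$. So the same holds on $L^{p'}((0,\infty),\B^*)$, and Proposition~\ref{square} proves $(d)$.

\subsection{} \fbox{$(d)\Rightarrow(a)$} By the scalar case of what we have just proved, $\LL_\alpha^{iu}$ maps $\DD_p(\B)$ into itself. Then $(d)$ and Proposition~\ref{single} give $\|\lambda^{iu}\|_{\LL_\alpha}<\infty$ for every $u\in\R$.

Extend $\LL_\alpha$ to $L^2(\R)$ as the zero operator on $L^2(-\infty,0)$, and let $A_r$ be the conjugate of $2r^2\LL_\alpha$ under $f\mapsto f(1+r\,\cdot)$. Then $\|\lambda^{iu}\|_{A_r}=\|\lambda^{iu}\|_{\LL_\alpha}$. Integration by parts against the eigenfunctions shows that $C_c^\infty(0,\infty)$ lies in the domain of $\LL_\alpha$, which acts there by its differential expression. Hence every $\phi\in C_c^\infty(\R)$ is in the domain of $A_r$ for small $r$, and $A_r\phi\to-\phi''$ in $L^2(\R)$.

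For $g\in L^2(\R)$ and $v_r=(A_r-i)^{-1}g$ we have $\langle v_r,(A_r+i)\phi\rangle=\langle g,\phi\rangle$. So every weak limit point $v$ of $v_r$ solves $-v''-iv=g$. Lemma~\ref{blowup} applies, and $\B$ is UMD. This completes the proof of Theorem~\ref{main}.

\end{document}
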